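\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\lcm}{lcm}
\spnewtheorem{algorithm}[theorem]{Algorithm}{\bfseries}{\itshape}

\title{Coleman Integrals and All Other $p$-adic Periods in Average Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
For a fixed mixed motive over $\Q$, we compute the matrices of Frobenius on its
de Rham realization, at all but finitely many primes $p\le N$, in time
$O(N\log^3N)$ times a polynomial in the precision. A single prime takes time
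$p^{1/2+o(1)}$. The same bounds follow for iterated Coleman integrals on any
curve over a number field, for $p$-adic regulators and Abel--Jacobi classes in
any dimension, and for local $p$-adic heights.
\end{abstract}

\section{Introduction}

A Coleman integral is determined by the action of Frobenius, and a lift of
Frobenius has degree at least $p$. It is therefore natural that the integration
algorithm of Balakrishnan, Bradshaw and Kedlaya \cite{bbk} takes time linear in
$p$. Their paper treats single integrals on hyperelliptic curves, and it ends
with three problems: iterated integrals, more general curves, and a better
dependence on $p$.

The first two problems have been addressed in \cite{bal,bt,ck}. On the third,
Best \cite{best} obtained square-root time for single integrals on odd degree
hyperelliptic curves. Much more is known for zeta functions. After treating
hyperelliptic curves \cite{h14}, Harvey \cite{h15} computed the Euler factors of
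an arbitrary arithmetic scheme at all $p\le N$ in time $N\log^{3+o(1)}N$, which
is polynomial in $\log p$ on average. However, his general algorithm counts
points, and so sees only the eigenvalues of Frobenius. Coleman integrals,
regulators and heights are off-diagonal entries of Frobenius matrices, and the
eigenvalues carry no information about them.

We show that the whole matrix can be computed just as quickly, in every
dimension and without any smoothness or properness hypothesis. By a
\emph{motive} we mean a Nori motive over $\Q$; the basic example is $H^i(X,Y)$,
for any quasi-projective variety $X$ over a number field and any closed
subvariety $Y$. The entries of the Frobenius $\varphi_p$ in a rational basis of
the de Rham realization are the \emph{$p$-adic periods} of the motive.

\begin{theorem}\label{thm:main}
Fix a motive $M$ and a $\Q$-basis of $M_{\dR}$. There are constants $p_0,\gamma$
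and deterministic algorithms which, given $\lambda\ge1$, compute the matrix of
$\varphi_p$ modulo $p^\lambda$
\begin{enumerate}
\item[(a)] for all primes $p_0<p\le N$, in $O(\lambda^\gamma N\log^3N)$ bit
operations;
\item[(b)] for one prime $p>p_0$, in $O(\lambda^\gamma p^{1/2}\log^\gamma p)$ bit
operations.
\end{enumerate}
\end{theorem}

At fixed precision, the cost in (a) is $O(\log^4N)$ per prime. This is optimal
up to logarithmic factors, since the output occupies on the order of $N$ bits.
The bounds (a) and (b) extend to the following quantities; precise statements
are in Section~\ref{sec:apps}.

\begin{itemize}
\item \textit{Iterated Coleman integrals.}
The curve, the number field and the length are arbitrary but fixed. These are
the integrals used in Chabauty's method and its nonabelian generalization. They
include values of $p$-adic multiple polylogarithms at algebraic points.

\item \textit{$p$-adic regulators and Abel--Jacobi classes.}
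We treat any extension of $\Q(0)$ by a motive of negative weights. Earlier
algorithms concern particular cases, such as number fields \cite{bdj} and $K_2$
of elliptic curves \cite{ac}.

\item \textit{$p$-adic heights.}
We treat the Coleman--Gross local pairing at ordinary primes on any curve over
$\Q$. (For hyperelliptic curves and one prime at a time, see \cite{bb}.)
\end{itemize}

The proof has three parts. First, we realize every motive in the top cohomology
of the complement of a hypersurface $f=0$ in affine space, relative to some
coordinate hyperplanes. Second, although $f$ may be very singular, we control
the denominators in this cohomology uniformly in $p$. The result is a formula
for $\varphi_p^{-1}$ modulo $p^\lambda$ which involves only $\lambda^{O(1)}$
coefficients of powers of $f$. Third, we compute these coefficients.

The third part is Harvey's method \cite{h15}, built on the remainder trees of
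\cite{cgh}; we include the proofs in the form we need. The second part uses the
Cartier operator in the manner of Beukers and Vlasenko \cite{bv}, a truncation
like that in Harvey's trace formula, and a relative version of an estimate of
Abbott, Kedlaya and Roe \cite[\S2.2]{akr}.

The theorem has limits. It does not give polynomial time at an individual
prime, and it says nothing about the nonvanishing of regulators or heights. The
constants depend on $M$, and finitely many data attached to $M$ are built into
the algorithms, which have not been implemented.

\section{Frobenius structures on de Rham cohomology}\label{sec:frob}

In this section we recall the properties of $\varphi_p$ that we use.
``Almost all'' means all but finitely many. A variety over a number field $K$ is
regarded as a variety over $\Q$. This does not change its de Rham cohomology,
and it assembles the semilinear Frobenius maps at the places above $p$ into one
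$\Q_p$-linear map.

Motives form an abelian category, in which every object is a subquotient of a
finite direct sum of Tate twists of objects $H^i(X,Y)$ with $X$ affine and
$X\setminus Y$ smooth \cite[Chapters 7 and 9]{hms}. The following is the Ogus
realization of Chiarellotto, Lazda and Mazzari \cite{clm}.

\begin{theorem}\label{thm:ogus}
For each motive $M$ and almost all $p$, there is an automorphism $\varphi_p$ of
$M_{\dR}\otimes\Q_p$. Each instance of the following holds for almost all $p$.
\begin{enumerate}
\item[(a)] (Functoriality) Morphisms of motives commute with $\varphi_p$. So do
the maps on cohomology induced by morphisms in Voevodsky's category
$\mathrm{DM}_{gm}(\Q)$. Twisting by $\Q(j)$ multiplies $\varphi_p$ by $p^{-j}$.
\item[(b)] (Comparison) If $X$ is smooth and $Y$ is a simple normal crossings
divisor, then $H^i_{\dR}(X,Y)\otimes\Q_p$ is the rigid cohomology of the
reduction of $(X,Y)$, and $\varphi_p$ is its Frobenius.
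\item[(c)] (Weights) The weight filtration $W_\bullet M_{\dR}$ is stable under
$\varphi_p$, and the eigenvalues on the graded piece of weight $w$ are Weil
numbers of weight $w$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:eigen}
The weight spectral sequence used in \cite{clm} shows that each eigenvalue of
$\varphi_p$ has the form $p^j\alpha$. Here $j$ is bounded, with $j\ge0$ if
$M=H^i(X,Y)$, and $\alpha$ is a Frobenius eigenvalue of one of finitely many
fixed smooth projective varieties. By \cite{km}, $\alpha$ is an algebraic
integer of bounded degree, all of whose conjugates have size $p^{O(1)}$.
\end{remark}

\section{Explicit Frobenius matrices}\label{sec:explicit}

Let $f\in\Z[x_1,\dots,x_n]$ have degree $d\ge1$, and let $0\le s\le n$. Put
\[
U=\A^n\setminus\{f=0\},\qquad \Delta=\{x_1\cdots x_s=0\},\qquad R=\Q[x,1/f].
\]
For $I\subseteq\{1,\dots,s\}$, the \emph{stratum} $\Delta_I$ is the subspace on
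which $x_i=0$ for all $i\in I$. We abbreviate $H^*(T,T\cap\Delta)$ to
$H^*(T,\Delta)$, and we call $H^n(U,\Delta)$ a \emph{standard motive}.

\subsection{Reduction to standard motives}

\begin{proposition}\label{prop:standard}
For every motive $M$, the space $M_{\dR}$ is a subquotient of the realization of
a finite direct sum of Tate twists of standard motives, compatibly with
$\varphi_p$ for almost all $p$.
\end{proposition}

\begin{proof}
We may assume that $M=H^i(X,Y)$ with $X\setminus Y$ smooth. By resolution of
singularities and excision, we may assume that $X$ is smooth and connected and
that $Y=Y_1\cup\dots\cup Y_s$ has simple normal crossings. Passing to a torsor
under a vector bundle (Jouanolou's device), we may also assume that $X$ is
affine.

\emph{Step 1: making the $Y_j$ principal.} Let $\sigma_j$ be the canonical
section of the line bundle $L_j=\cO(Y_j)$, and put
\[
X'=\{(t,v)\in\A^s\times(L_1\oplus\dots\oplus L_s):\ t_jv_j=\sigma_j
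\text{ for all }j\}.
\]
At any point of $X$, the $\sigma_j$ that vanish are part of a coordinate system.
Hence $X'$ is smooth and affine, and at any point of $X'$ the $t_j$ that vanish
are part of a coordinate system. Put $Y'=\{t_1\cdots t_s=0\}$. On complex
points, the map of pairs $(X',Y')\to(X,Y)$ has a continuous section: choose
Hermitian metrics and set $t_j=|\sigma_j|^{1/2}$ and
$v_j=\sigma_j/|\sigma_j|^{1/2}$, with $v_j=0$ on $Y_j$. So $H^i(X,Y)$ injects
into $H^i(X',Y')$.

Replace $(X,Y)$ by $(X',Y')$, and choose a closed embedding $X\subset\A^a$ with
$x_j=t_j$ for $j\le s$. Then $Y=X\cap\Delta$, and $X$ is transversal to every
stratum. After adding coordinates, the codimension $c$ of $X$ exceeds $s$.

\emph{Step 2: passing to a hypersurface complement.} Let $g_1,\dots,g_r$
generate the ideal of $X$. In $\A^{a+r}$, put
\[
f=1-y_1g_1-\dots-y_rg_r,\qquad Z=\{f=0\},\qquad U=\A^{a+r}\setminus Z.
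\]
The projection $Z\to\A^a\setminus X$ is a torsor under a vector bundle. Thus $Z$
is smooth and transversal to the strata, and
$H^*(Z,\Delta)=H^*(\A^a\setminus X,\Delta)$. Affine space has no cohomology
relative to $\Delta$ in positive degrees. So with $n=i+2c$, the Gysin sequences
give surjections
\begin{gather*}
H^n(U,\Delta)\twoheadrightarrow H^{n-1}(Z,\Delta)(-1),\\
H^{n-1}(\A^a\setminus X,\Delta)\twoheadrightarrow H^i(X,Y)(-c).
\end{gather*}
These relative Gysin sequences come from $\mathrm{DM}_{gm}(\Q)$. Indeed,
homotopy purity \cite[\S3.2]{mv} is given by a zigzag of maps which is natural
for transversal morphisms of smooth closed pairs, so it passes to the total
cofibre of the cube of strata. Hence Theorem~\ref{thm:ogus}(a) applies.

\emph{Step 3: passing to the top degree.} If $n>a+r$, then $H^n(U,\Delta)=0$
because $U$ is affine. Otherwise let $L\subseteq\A^{a+r}$ be a general affine
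subspace of dimension $n$ over $\Q$. By the Lefschetz theorem for hypersurface
complements \cite{hl}, the pair $(U\cap\Delta_I,\,U\cap\Delta_I\cap L)$ has no
cohomology in degrees at most $n-|I|$. Relative cohomology is computed by the
total complex of the strata, with $\Delta_I$ shifted up by $|I|$. It follows
that $H^n(U,\Delta)\to H^n(U\cap L,\Delta)$ is injective.

Since $s<n$, the functions $x_1,\dots,x_s$ are part of an affine coordinate
system on $L$. After we clear denominators in $f|_L$, the motive
$H^n(U\cap L,\Delta)$ is therefore standard (or zero, if $f|_L$ is constant).
\qed
\end{proof}

It thus suffices to prove Theorem~\ref{thm:main} for a standard motive. We fix
one until the end of Section~\ref{sec:precision}.

\subsection{A basis for de Rham cohomology}\label{sec:basis}

The cohomology of $(U,\Delta)$ is computed by the forms on $U$ that restrict to
zero on each component of $\Delta$. Put $\xi_i=x_i$ for $i\le s$ and $\xi_i=1$
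for $i>s$. Identifying $a\in R$ with the form $a\,dx_1\cdots dx_n$, we get
\begin{equation}\label{eq:H}
\cH:=H^n_{\dR}(U,\Delta)=R\Big/\sum_{i=1}^n\partial_i(\xi_iR).
\end{equation}
Choose a basis $\omega_1,\dots,\omega_\nu$ of $\cH$ consisting of elements
$x^u/f^m$ with a common $m\ge1$. Let $\rho:R\to\Q^\nu$ send an element to the
coordinates of its class. The map $\rho$ does not depend on any prime. Let $R_r$
be the $\Z$-span of the $x^v/f^j$ with $|v|\le r$ and $0\le j\le r$, where $|v|$
is the sum of the entries of $v\in\N^n$.

For a prime $p$, let $R^\dagger$ be the weak completion of $\Z_p[x,1/f]$,
tensored with $\Q$ \cite{vdp}. It is spanned over $\Q$ by the series
\begin{equation}\label{eq:series}
\sum_{k\ge0}p^ka_k,\qquad a_k\in\Z_pR_{c(k+1)},
\end{equation}
where the integer $c$ may depend on the series. The complex of forms vanishing
on $\Delta$ is resolved by the de Rham complexes of the strata, both before and
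after weak completion. So for almost all $p$, Theorem~\ref{thm:ogus}(b) gives
\begin{equation}\label{eq:MW}
\cH\otimes\Q_p\ \cong\ R^\dagger\Big/\sum_{i=1}^n\partial_i(\xi_iR^\dagger).
\end{equation}
The Frobenius lift $\phi(x_i)=x_i^p$ of $R^\dagger$ preserves every stratum.
Hence $\varphi_p$ is induced by $a\mapsto p^n(x_1\cdots x_n)^{p-1}\phi(a)$.

\subsection{The Cartier operator}

Applying $\phi$ multiplies pole orders by $p$, so we work with a left inverse
instead. Write $\one=(1,\dots,1)$. The ring $R^\dagger$ is free over
$\phi(R^\dagger)$ on the $x^u$ with $0\le u_i<p$, and we define
\[
\kappa\Big(\sum_u x^u\phi(a_u)\Big)=a_{(p-1)\one}.
\]
Thus $\kappa(\phi(a)b)=a\,\kappa(b)$. For a polynomial $g$, write $g_w$ for the
coefficient of $x^w$, taken to be zero if $w$ has a negative entry. Then
$\kappa(g)=\sum_v g_{pv+(p-1)\one}\,x^v$.

Evaluating on the elements $x^u\phi(a)$, one finds that
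$\kappa(\partial_ib)=p\,\partial_i\kappa(x_i^{p-1}b)$ for all $b$. In particular
$\kappa(\partial_i(x_ib))=p\,\partial_i(x_i\kappa(b))$. So $\kappa$ acts on
\eqref{eq:MW}, and by the formula for $\varphi_p$ it acts as
\[
\Psi_p:=p^n\varphi_p^{-1}.
\]

Assume $p\ge m$, and put $g=\phi(f)-f^p\in p\Z[x]$. The expansion
$f^{-p}=\sum_{k\ge0}g^k/\phi(f)^{k+1}$ gives
\begin{equation}\label{eq:cartier}
\kappa\Big(\frac{x^u}{f^m}\Big)
=\sum_{k\ge0}\frac{\kappa(x^uf^{p-m}g^k)}{f^{k+1}}.
\end{equation}
Since $g/\phi(f)=1-f^p/\phi(f)$, we have
\[
\sum_{k<\ell}\frac{g^k}{\phi(f)^{k+1}}
=\frac{1-(1-f^p/\phi(f))^\ell}{f^p}
=\sum_{j=1}^\ell(-1)^{j-1}\binom{\ell}{j}\frac{f^{p(j-1)}}{\phi(f)^j}.
\]
The terms of \eqref{eq:cartier} with $k<\ell$ therefore add up to
\begin{equation}\label{eq:truncated}
\sum_{j=1}^{\ell}(-1)^{j-1}\binom{\ell}{j}\sum_{|v|\le|u|+dj}
\big(f^{pj-m}\big)_{p(v+\one)-u-\one}\ \frac{x^v}{f^j}.
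\end{equation}
Here $p$ appears only in the coefficients of the powers of $f$. In particular,
the set of forms $x^v/f^j$ that must be reduced is the same for all $p$.

\subsection{Coefficients of powers}

Let $F=\sum_yF_yx^y\in\Z[x_0,\dots,x_n]$ be the homogenization of $f$, and put
$G=x_0^d+\dots+x_n^d$. Let $e_0,\dots,e_n$ be the standard basis of $\Z^{n+1}$.
Put $h=(n+1)(d-1)+1$ and $B=\{t\in\N^{n+1}:|t|=h\}$. For each $t\in B$ we can
choose an index $i=i(t)$ with $t_i\ge d$. For $z\in\Z^{n+1}$ and $b\in\Z$,
define a matrix $T(z,b)$, acting on vectors $V=(V_t)_{t\in B}$, by
\[
\big(T(z,b)V\big)_t=\sum_yF_y\,(z_i-t_i+d-by_i)\,V_{t-de_i+y},\qquad i=i(t).
\]
Its size is fixed, and its entries have degree at most $1$ in $(z,b)$. The next
lemma is a form of the deformation recurrence of \cite[\S4]{h15}.

\begin{lemma}[Harvey]\label{lem:recurrence}
Let $k\ge0$ and $|z|=dk+h$. Define a vector $J$ by $J_t=1/(a_0!\cdots a_n!)$ if
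$z-t=da$ with $a\in\N^{n+1}$, and $J_t=0$ otherwise. Then
\begin{equation}\label{eq:product}
\big((F^k)_{z-t}\big)_{t\in B}=d^{-k}\,T(z,k)\cdots T(z,1)\,J.
\end{equation}
\end{lemma}

\begin{proof}
Put $P_b=G^{k-b}F^b$ and $V^{(b)}=((P_b)_{z-t})_{t\in B}$. With
$\theta_i=x_i\partial_i$, the product rule gives, for $1\le b\le k$,
\[
\theta_i(FP_{b-1})=d(k-b+1)\,x_i^dP_b+b\,(\theta_iF)P_{b-1}.
\]
Take $i=i(t)$ and compare the coefficients of $x^{z-t+de_i}$. This yields
$d(k-b+1)V^{(b)}=T(z,b)V^{(b-1)}$. Finally, $V^{(0)}=k!\,J$ by the multinomial
theorem. \qed
\end{proof}

The coefficient needed in \eqref{eq:truncated} is the entry $t=he_0$ of
\eqref{eq:product}, for
\begin{equation}\label{eq:z}
k=pj-m,\qquad w=p(v+\one)-u-\one,\qquad z=(dk+h-|w|,\ w).
\end{equation}
For fixed $u,v,j$, the vector $z$ is an affine-linear function of $p$.

\begin{algorithm}[Frobenius matrices]\label{alg:main}\ \\
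\textbf{Input:} An integer $\lambda\ge1$, and a set $\mathcal P$ consisting
either of all primes in $(p_0,N]$ or of one prime $p>p_0$.\\
\textbf{Output:} The matrix of $\Psi_p$ modulo $p^\lambda$ for each
$p\in\mathcal P$.

\noindent For each basis element $x^u/f^m$, do the following.
\begin{enumerate}
\item Compute $\rho(x^v/f^j)\in\Q^\nu$ for $1\le j\le2\lambda$ and
$|v|\le|u|+dj$.
\item For each such $(v,j)$, take $k,z$ as in \eqref{eq:z}. Compute the matrix
product in \eqref{eq:product}, and the factorials occurring in $J$, modulo
$p^{10\lambda}$ for all $p\in\mathcal P$ at once (Lemma~\ref{lem:tree}).
\item For each $p\in\mathcal P$, use these data to evaluate $\rho$ on
\eqref{eq:truncated} with $\ell=2\lambda$. Output the result as the column of
$\Psi_p$ belonging to $x^u/f^m$.
\end{enumerate}
\end{algorithm}

\section{Precision and complexity}\label{sec:precision}

\subsection{Precision estimates}

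For singular $f$ the Griffiths--Dwork reduction formulas are not available. We
study $\rho$ through a compactification, which is used only in the proofs.

\begin{proposition}\label{prop:rho}
There is an integer $C\ge1$ such that the following hold for all $r\ge1$ and all
$a\in R_r$.
\begin{enumerate}
\item[(a)] For every prime $p>C$, we have
$v_p(\rho(a))\ge-C\lfloor\log_p(Cr)\rfloor$.
\item[(b)] We have $a=\sum_j\rho(a)_j\,\omega_j+\sum_i\partial_i(\xi_ib_i)$ for
some $b_i\in\Q R_{Cr}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Embed $U$ as a closed subvariety of an affine space, take its projective
closure, and resolve by blowing up centres at infinity. We obtain a smooth
projective $\overline U$, with boundary $D=\sum D_i$, such that
$D+\overline\Delta$ has simple normal crossings. Here $\overline\Delta$ is the
closure of $U\cap\Delta$. There is an ample effective divisor $A$ with support
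$D$: take a large multiple of the pullback of the hyperplane at infinity, and
subtract a suitable exceptional divisor.

Spread these data out over a ring $S=\Z[1/N_0]$, so that the crossings are
relative normal crossings. For an effective divisor $E=\sum m_iD_i$, consider
the complex of vector bundles
\[
\cK(E)=\Omega^\bullet_{\overline U/S}\big(\log(D+\overline\Delta)\big)
(E-\overline\Delta).
\]
On $U$ it is the complex of forms vanishing on $\Delta$.

Put $E'=E-m_1D_1$. We claim that $\lcm(1,\dots,m_1)$ kills the cohomology
sheaves of $\cK(E)/\cK(E')$. Work locally, with \'etale coordinates adapted to
$D+\overline\Delta$ in which $D_1=\{t=0\}$. \'Etale maps lift uniquely along
nilpotent thickenings, so the coordinates identify the scheme $m_1D_1$ with
$D_1\times_S\Spec S[t]/(t^{m_1})$. The quotient complex then splits into
subcomplexes according to the power $t^{-j}$, $1\le j\le m_1$. On the $j$-th of
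these, contraction with $t\partial_t$ is a homotopy from $-j$ to $0$. This
proves the claim.

It follows that $\lcm(1,\dots,m_1)^{n+1}$ kills the hypercohomology of the
quotient. Removing the components of $E$ one at a time, we find that
\begin{equation}\label{eq:transition}
\HH^n(\cK(0))\longrightarrow\HH^n(\cK(E))
\end{equation}
has kernel and cokernel killed by $\prod_i\lcm(1,\dots,m_i)^{n+1}$. Passing to
the limit over $E$ shows that $\HH^n(\cK(E))\otimes\Q=\cH$ for every $E$.

There is a constant $c_1$ such that every $a\in R_r$ defines a global section of
$\cK^n(c_1rA)$, and hence a class in $\HH^n(\cK(c_1rA))$. The image of
$\HH^n(\cK(0))$ in $\cH$ is a finitely generated $S$-module, so its coordinates
are $p$-integral for almost all $p$. As
$v_p(\lcm(1,\dots,k))=\lfloor\log_pk\rfloor$, part (a) follows from
\eqref{eq:transition}.

For (b), work over $\Q$. Enlarge $c_1$ so that the $\omega_j$ are sections of
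$\cK^n(c_1A)$, and so that the terms of $\cK(kA)$ have no higher cohomology for
$k\ge c_1$ (Serre vanishing). Then global sections compute $\HH^n(\cK(c_1rA))$.
Hence $a-\sum_j\rho(a)_j\omega_j=d\eta$ for some
$\eta\in\Gamma(\cK^{n-1}(c_1rA))$. Now $\bigoplus_{k\ge0}\Gamma(\cK^{n-1}(kA))$
is a finitely generated module over the finitely generated algebra
$\bigoplus_{k\ge0}\Gamma(\cO(kA))$. So $\eta$ is a combination of finitely many
fixed forms vanishing on $\Delta$, with coefficients that are polynomials of
degree $O(r)$ in finitely many fixed elements of $R$. This gives (b). \qed
\end{proof}

\begin{lemma}\label{lem:continuity}
For almost all $p$, the class of a series \eqref{eq:series} under the
isomorphism \eqref{eq:MW} has coordinates $\sum_kp^k\rho(a_k)$.
\end{lemma}

\begin{proof}
The sum converges by Proposition~\ref{prop:rho}(a). Suppose that the series is
zero in $R^\dagger$, and let $s_K$ be the sum of its terms with $k<K$. Then
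$s_K\in p^K\Z_p[x,1/f]$. Moreover $f^{cK}s_K$ is a polynomial of degree at most
$c(d+1)K$, and it is divisible by $p^K$ because $f\not\equiv0\pmod p$. So
$s_K\in p^K\Z_pR_{c(d+1)K}$, and $\rho(s_K)\to0$.

The sum therefore defines a linear map $R^\dagger\to\Q_p^\nu$ extending $\rho$.
Differentiating term by term shows that it kills each
$\partial_i(\xi_iR^\dagger)$. It is thus a left inverse of the isomorphism
\eqref{eq:MW}, and hence its inverse. \qed
\end{proof}

\begin{proposition}\label{prop:correct}
For a suitable $p_0$, independent of $\lambda$, the matrix of $\Psi_p$ is
$p$-integral for all $p>p_0$, and Algorithm~\ref{alg:main} is correct.
\end{proposition}

\begin{proof}
Let $c$ be the maximum of $|u|+d$ over the basis elements. Choose $k_0$ such
that $C\log_2(Cc(k+1))\le k/2$ for $k\ge k_0$. Take $p_0$ larger than
$Cc(k_0+1)$, than $m$, and than the finitely many primes excluded so far. Then
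\[
C\lfloor\log_p(Cc(k+1))\rfloor\le k/2\qquad(k\ge0,\ p>p_0),
\]
because the left side vanishes for $k<k_0$. By Proposition~\ref{prop:rho}(a),
\begin{equation}\label{eq:half}
v_p(\rho(a))\ge-k/2\qquad\text{for all }a\in R_{c(k+1)}.
\end{equation}

The $k$-th term of \eqref{eq:cartier} lies in $p^kR_{c(k+1)}$, so its image
under $\rho$ has valuation at least $k/2$. By Lemma~\ref{lem:continuity},
$\Psi_p$ is integral, and the terms with $k\ge2\lambda$ do not affect it modulo
$p^\lambda$.

The vectors in step 1 have valuation at least $-\lambda$, by \eqref{eq:half}. So
it is enough to know the coefficients in \eqref{eq:truncated} modulo
$p^{2\lambda}$. In \eqref{eq:product}, the integer $d$ is a $p$-adic unit, and
\[
v_p(a_0!\cdots a_n!)\le v_p((pj-m)!)\le 2j\le4\lambda.
\]
Hence step 2 determines $J$ modulo $p^{10\lambda-8\lambda}$, and it determines
\eqref{eq:product} modulo $p^{2\lambda}$. \qed
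\end{proof}

\subsection{Complexity analysis}

We use that integers of $b$ bits can be multiplied, or divided with remainder,
in $O(b\log b)$ bit operations \cite{hvdh}. The first half of the next lemma is
the accumulating remainder tree of \cite{cgh}, with Harvey's device of treating
$p$ as a variable \cite{h15}. The second half goes back to \cite{cc}.

\begin{lemma}\label{lem:tree}
Let $A(P,b)$ be a square matrix of fixed size, whose entries are integer
polynomials of degree at most $1$ with coefficients $O(\lambda)$. Let
$\mu=O(\lambda)$, and let integers $0\le k_p=O(\lambda p)$ be given. Then
\[
A(p,k_p)\cdots A(p,1)\bmod p^\mu
\]
can be computed for all $p\le N$ in time $\lambda^{O(1)}\cdot O(N\log^3N)$, and
for one $p$ in time $O(p^{1/2}(\lambda\log p)^{O(1)})$.
\end{lemma}

\begin{proof}
Work over $\Z[P]/(P^\mu)$, which maps to $\Z/p^\mu$ by $P\mapsto p$. Let
$K=\max k_p=O(\lambda N)$. Attach to each $k\le K$ the matrix $A(P,k)$ and the
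modulus $\prod_{p:\,k_p=k}p^\mu$. Build a balanced binary tree of subintervals
of $[1,K]$.

Going up the tree, compute at each node the product of its matrices and the
product of its moduli. Going down, compute at each node the product of all the
matrices that precede its interval, reduced by the modulus of the node. For a
left child this requires one reduction; for a right child it requires a
multiplication by the product stored at its sibling, and a reduction. The
answers are then read off at the leaves.

A product of $l$ of the matrices has coefficients of $O(l\log(\lambda N))$ bits,
and the product of all the moduli has $O(\mu N)$ bits. So each of the
$O(\log(\lambda N))$ levels costs $\lambda^{O(1)}\cdot O(N\log^2N)$.

For one prime, put $l=\lfloor\sqrt{k_p}\rfloor$. Compute the polynomial matrix
$A(p,X+l)\cdots A(p,X+1)$ over $\Z/p^\mu$ by a product tree, and evaluate it at
$X=0,l,\dots,(l-1)l$ by fast multipoint evaluation. Multiply the values together
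with the $O(l)$ remaining factors. This takes $l(\log l)^{O(1)}$ ring
operations. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:standard} we may assume that $M$ is standard. Indeed,
twists, subquotients and fixed changes of basis cost a bounded number of digits.

Algorithm~\ref{alg:main} involves $O(\lambda^{n+1})$ pairs $(v,j)$. In step 1,
clear the powers of $f$ from the identity in Proposition~\ref{prop:rho}(b). This
gives a solvable linear system over $\Q$ of bit size $\lambda^{O(1)}$, and any
solution yields $\rho(x^v/f^j)$. So step 1 takes time $\lambda^{O(1)}$. Step 2
consists of $O(\lambda^{n+1})$ applications of Lemma~\ref{lem:tree}, the
factorials being the case $A(P,b)=b$. Step 3, including the powers $d^{-k}$,
takes time $\lambda^{O(1)}\cdot O(\log^3p)$ for each prime.

Finally, $v_p(\det\varphi_p)\ge0$ by Remark~\ref{rem:eigen}, so
$v_p(\det\Psi_p)\le n\nu$. Since $\Psi_p$ is integral, its value modulo
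$p^{\lambda+2n\nu}$ determines $\varphi_p=p^n\Psi_p^{-1}$ modulo $p^\lambda$.
\qed
\end{proof}

The last paragraph also shows that, for any motive, the valuations of the
entries of $\varphi_p$ are bounded below independently of $p$.

\begin{example}
Take $n=1$, $s=0$ and $f=x^2-a$ with $a\ne0$. Modulo $p$, only the term $k=0$ of
\eqref{eq:cartier} contributes. It shows that $\Psi_p$ multiplies the class of
$dx/f$ by
\[
(f^{p-1})_{p-1}=\binom{p-1}{(p-1)/2}(-a)^{(p-1)/2}\equiv a^{(p-1)/2}\pmod p.
\]
This is the Legendre symbol, as expected from the residues $\pm1/(2\sqrt a)$ of
$dx/f$.
\end{example}

\section{Integrals, regulators and heights}\label{sec:apps}

We say that a quantity depending on $p$ is \emph{quickly computable} if both
bounds of Theorem~\ref{thm:main} hold for it. By Theorem~\ref{thm:ogus}(c),
there is a unique projector $\pi_w$ of $M_{\dR}\otimes\Q_p$ onto
$W_wM_{\dR}\otimes\Q_p$ that commutes with $\varphi_p$.

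\begin{lemma}\label{lem:projector}
The projector $\pi_w$ is quickly computable, and the valuations of its entries
are bounded below.
\end{lemma}

\begin{proof}
In a rational basis adapted to $W_w$, write
\[
\varphi_p=\begin{pmatrix}A&B\\0&D\end{pmatrix},\qquad
\pi_w=\begin{pmatrix}1&S\\0&0\end{pmatrix}.
\]
Then $AS-SD=B$. The determinant of this linear system is $\prod(\alpha-\delta)$,
where $\alpha$ and $\delta$ run over the eigenvalues of $A$ and $D$. Each factor
is nonzero, since the weights differ. By Remark~\ref{rem:eigen}, a bounded power
of $p$ times each factor is an algebraic integer of norm at most $p^{O(1)}$ in
absolute value. So the determinant has bounded valuation, and solving the system
loses a bounded number of digits. \qed
\end{proof}

This system plays the role of the fundamental linear system of \cite{bbk}.

\subsection{Iterated Coleman integrals}

\begin{corollary}\label{cor:coleman}
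Let $V$ be a smooth geometrically connected affine curve over a number field
$K$. Let $P,Q\in V(K)$, and let $\eta_1,\dots,\eta_r$ be regular $1$-forms on
$V$. Then the Coleman integral $\int_P^Q\eta_1\cdots\eta_r\in K\otimes\Q_p$ is
quickly computable.
\end{corollary}

\begin{proof}
We may assume that $P\ne Q$. Let $Y\subset V^r$ be the union of the divisors
$z_1=P$, $z_i=z_{i+1}$ and $z_r=Q$, and put $M=H^r(V^r,Y)$. Beilinson's
construction \cite[\S3]{dg} identifies $M_{\dR}$ with $H^0$ of the bar complex
of $V$, with endpoints $P,Q$, truncated at length $r$. The graded pieces for the
length filtration are the $H^1(V)^{\otimes k}$ with $k\le r$. So
$W_0M_{\dR}=K$ is spanned by the empty word.

Beilinson's identification is a formal consequence of the cosimplicial structure
on the powers of $V$ and of the K\"unneth formula. It therefore also holds for
overconvergent forms, naturally for maps that fix the endpoints.

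Coleman integration is a linear map $I:M_{\dR}\otimes\Q_p\to K\otimes\Q_p$ which
is the identity on $W_0$. For almost all $p$, the points $P$ and $Q$ are
integral and have distinct reductions at every place above $p$. There is then a
Frobenius lift on the weak completion of $V$ which fixes both points and is
semilinear over the Frobenius $\sigma$ of $K\otimes\Q_p$. It preserves $Y$ and
so computes $\varphi_p$. The change of variables formula for Coleman integrals
\cite{besser} gives $I\circ\varphi_p=\sigma\circ I$. Hence $I=\pi_0$. Now apply
Lemma~\ref{lem:projector} to the fixed class of the word $\eta_1\cdots\eta_r$.
\qed
\end{proof}

\subsection{Regulators}

Homologically trivial cycles and elements of higher $K$-groups of smooth
projective varieties give rise to extensions of motives
\begin{equation}\label{eq:ext}
0\to M\to E\to\Q(0)\to0,\qquad M=W_{-1}M.
\end{equation}
The $p$-adic regulator, or Abel--Jacobi class, of \eqref{eq:ext} is its class as
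an extension of filtered Frobenius modules. Explicitly, it is the element
$e_F-e_\varphi$ of $(M_{\dR}/F^0)\otimes\Q_p$, where $e_F\in F^0E_{\dR}$ lifts
$1$ and $e_\varphi$ is the unique $\varphi_p$-invariant lift of $1$.

\begin{corollary}
The $p$-adic regulator of any extension \eqref{eq:ext} is quickly computable.
\end{corollary}

\begin{proof}
We may take $e_F$ rational and independent of $p$. Then
$e_F-e_\varphi=\pi_{-1}(e_F)$, and Lemma~\ref{lem:projector} applies. \qed
\end{proof}

\subsection{Heights}

\begin{corollary}
Let $X$ be a smooth projective geometrically connected curve over $\Q$. Let
$D_1,D_2$ be divisors of degree $0$, supported on disjoint sets of rational
points. At ordinary primes, the Coleman--Gross local height $h_p(D_1,D_2)$, for
the $p$-adic logarithm and the unit root subspace, is quickly computable.
\end{corollary}

\begin{proof}
We may assume that $D_1\ne0$. Put $V=X\setminus|D_1|$, so that
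$W_1H^1(V)=H^1(X)$. Fix a form $\eta$ of the third kind over $\Q$ with residue
divisor $D_1$. By \cite{cg,besser2}, the height is $\int_{D_2}(\eta-\eta_p)$,
where $\eta_p$ is the holomorphic form congruent to $\pi_1[\eta]$ modulo the
unit root subspace.

For almost all $p$, a fixed basis of $H^1_{\dR}(X)$ adapted to $F^1$ spans the
crystalline lattice, and $\varphi_p\bmod p$ shows whether $p$ is ordinary. If it
is, the lattice is the direct sum of $F^1$ and the unit root part. Modulo
$p^\lambda$, the unit root part is the image of $\varphi_p^\lambda$. So by
Lemma~\ref{lem:projector}, the coordinates of $\eta_p$ in a fixed basis of
holomorphic forms are quickly computable, with valuations bounded below. Now
apply Corollary~\ref{cor:coleman} to $\eta$ and to that basis. \qed
\end{proof}

\section{Future directions}

\subsection{Practical algorithms}

Proposition~\ref{prop:standard} raises the dimension considerably, and the
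matrices $T(z,b)$ are large. For a curve one would want to use the reduction
formulas of the curve itself. The algorithms of Costa, Kedlaya and Roe
\cite{ckr} for hypergeometric $L$-functions show how much can be gained by
adapting the recurrence to the motive.

\subsection{A single prime}

For a fixed curve, the Frobenius eigenvalues at one prime can be found in time
polynomial in $\log p$ by $\ell$-adic methods. These methods use the fact that
the characteristic polynomial has integer coefficients of controlled size, and a
general $p$-adic period has no such description. We do not know whether the
exponent $1/2$ in Theorem~\ref{thm:main}(b) can be lowered for every motive.

\begin{thebibliography}{99}

\bibitem{akr} Abbott, T.G., Kedlaya, K.S., Roe, D.: Bounding Picard numbers of
surfaces using $p$-adic cohomology. S\'emin. Congr. 21 (2010)

\bibitem{ac} Asakura, M., Chida, M.: A numerical approach toward the $p$-adic
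Beilinson conjecture for elliptic curves over $\Q$. arXiv:2003.08888

\bibitem{bal} Balakrishnan, J.S.: Iterated Coleman integration for hyperelliptic
curves. In: ANTS X, Open Book Ser. 1 (2013)

\bibitem{bb} Balakrishnan, J.S., Besser, A.: Computing local $p$-adic height
pairings on hyperelliptic curves. Int. Math. Res. Not. (2012)

\bibitem{bbk} Balakrishnan, J.S., Bradshaw, R.W., Kedlaya, K.S.: Explicit
Coleman integration for hyperelliptic curves. In: ANTS IX (2010).
arXiv:1004.4936

\bibitem{bt} Balakrishnan, J.S., Tuitman, J.: Explicit Coleman integration for
curves. Math. Comp. 89 (2020)

\bibitem{besser} Besser, A.: Coleman integration using the Tannakian formalism.
Math. Ann. 322 (2002)

\bibitem{besser2} Besser, A.: The $p$-adic height pairings of Coleman--Gross and
of Nekov\'a\v{r}. In: Number Theory, CRM Proc. Lecture Notes 36 (2004)

\bibitem{bdj} Besser, A., de Jeu, R.: $\mathrm{Li}^{(p)}$-service? An algorithm
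for computing $p$-adic polylogarithms. Math. Comp. 77 (2008)

\bibitem{best} Best, A.J.: Explicit Coleman integration in larger
characteristic. In: ANTS XIII (2019). arXiv:1806.03393

\bibitem{bv} Beukers, F., Vlasenko, M.: Dwork crystals I. Int. Math. Res. Not.
(2021)

\bibitem{ck} Cai, Y., Keller, T.: Explicit Coleman integration over finite
extensions of $\Q_p$. arXiv:2610.33970

\bibitem{clm} Chiarellotto, B., Lazda, C., Mazzari, N.: The filtered Ogus
realisation of motives. J. Algebra 527 (2019). arXiv:1808.03146

\bibitem{cc} Chudnovsky, D.V., Chudnovsky, G.V.: Approximations and complex
multiplication according to Ramanujan. In: Ramanujan Revisited. Academic Press
(1988)

\bibitem{cg} Coleman, R.F., Gross, B.H.: $p$-adic heights on curves. Adv. Stud.
Pure Math. 17 (1989)

\bibitem{cgh} Costa, E., Gerbicz, R., Harvey, D.: A search for Wilson primes.
Math. Comp. 83 (2014)

\bibitem{ckr} Costa, E., Kedlaya, K.S., Roe, D.: Hypergeometric $L$-functions in
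average polynomial time. arXiv:2005.13640

\bibitem{dg} Deligne, P., Goncharov, A.B.: Groupes fondamentaux motiviques de
Tate mixte. Ann. Sci. \'Ecole Norm. Sup. 38 (2005)

\bibitem{hl} Hamm, H.A., L\^e, D.T.: Un th\'eor\`eme de Zariski du type de
Lefschetz. Ann. Sci. \'Ecole Norm. Sup. 6 (1973)

\bibitem{h14} Harvey, D.: Counting points on hyperelliptic curves in average
polynomial time. Ann. of Math. 179 (2014)

\bibitem{h15} Harvey, D.: Computing zeta functions of arithmetic schemes. Proc.
Lond. Math. Soc. 111 (2015). arXiv:1402.3439

\bibitem{hvdh} Harvey, D., van der Hoeven, J.: Integer multiplication in time
$O(n\log n)$. Ann. of Math. 193 (2021)

\bibitem{hms} Huber, A., M\"uller-Stach, S.: Periods and Nori Motives. Springer
(2017)

\bibitem{km} Katz, N.M., Messing, W.: Some consequences of the Riemann
hypothesis for varieties over finite fields. Invent. Math. 23 (1974)

\bibitem{mv} Morel, F., Voevodsky, V.: $\A^1$-homotopy theory of schemes. Publ.
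Math. IH\'ES 90 (1999)

\bibitem{vdp} van der Put, M.: The cohomology of Monsky and Washnitzer. M\'em.
Soc. Math. France 23 (1986)

\end{thebibliography}
\end{document}
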